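\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\pf}{\par\noindent$\vdash$\ \ }
\newcommand{\qed}{\nopagebreak\hfill$\dashv$\par\bigskip}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{Smooth ergodic diffeomorphisms in every isotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a closed connected manifold of dimension at least three, every isotopy class contains a $C^\infty$ diffeomorphism preserving an ergodic probability measure equivalent to volume. A diffeomorphism is a uniform limit of such maps exactly when it is chain transitive.
\end{abstract}

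\tableofcontents

\section{Introduction}

In 1941 Oxtoby and Ulam \cite{OU} proved that the typical volume preserving homeomorphism of a closed connected manifold of dimension at least two is ergodic. In particular the isotopy class of a homeomorphism is no obstacle to ergodicity. Their perturbations are only continuous, and they leave the corresponding smooth problem:

\begin{center}
Does every isotopy class of diffeomorphisms contain a $C^\infty$ map\\
with an ergodic invariant probability equivalent to volume?
\end{center}

Smooth ergodic maps have long been known on every manifold. Anosov and Katok \cite{AK} built them on the ball. Katok \cite{K}, Brin, Feldman and Katok \cite{BFK}, and Dolgopyat and Pesin \cite{DP} built Bernoulli examples in all dimensions greater than one. These maps are made in a ball of full measure and fix its complement, so the method does not reach a prescribed isotopy class. Some special classes are covered by hyperbolic models, such as the smooth pseudo-Anosov maps of Gerber and Katok \cite{GK}.

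Arbitrary classes have been treated in the $C^1$ category. Bonatti and Crovisier \cite{BC} showed that a generic volume preserving $C^1$ diffeomorphism is transitive. Avila, Crovisier and Wilkinson \cite{ACW} showed that it is ergodic if it has positive entropy, and a recent preprint \cite{Gen} removes this hypothesis. Such arguments cannot be repeated in the $C^\infty$ topology, where invariant tori of codimension one persist \cite{Y}. As far as we know, it was open whether every isotopy class contains even a $C^\infty$ map with a dense orbit.

We answer the question in all dimensions greater than two.

\begin{theorem}\label{isotopy}
Let $M$ be a closed connected manifold of dimension at least three. Every diffeomorphism of $M$ is isotopic to a $C^\infty$ diffeomorphism that preserves an ergodic probability measure equivalent to volume.
\end{theorem}

For such a map, Lebesgue almost every orbit is dense and equidistributed for one and the same measure. Theorem \ref{isotopy} follows from a description of all the diffeomorphisms that these maps approximate.

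\begin{theorem}[Main result]\label{main}
Let $M$ be as above and let $g$ be a $C^\infty$ diffeomorphism of $M$. The following are equivalent:
\begin{enumerate}
\item $g$ is chain transitive.
\item $g$ is a uniform limit of $C^\infty$ diffeomorphisms, isotopic to $g$, each preserving an ergodic probability measure equivalent to volume.
\end{enumerate}
\end{theorem}

The invariant density that we obtain is positive and integrable. We do not prove that it can be made smooth, and we do not treat surfaces.

\head{How does the proof go?}
The method of Anosov and Katok starts from a periodic map, and most isotopy classes contain none. We use instead maps that are periodic on finitely many regions, called \emph{reservoirs}, and for which almost every other orbit travels from one reservoir to another. The complicated dynamics forced by the isotopy class stays on a null set.

Motion near a reservoir is so slow that a small perturbation can redirect orbits almost at will. We use this to join most of the manifold into a single periodic tower, which becomes a new reservoir. By letting the tower cross the preceding reservoir very slowly, we keep the new invariant measure close to the old one. The main difficulty is that joining the orbits we want also joins orbits that we do not want. A general position argument and a monotone coordinate prevent these from recurring.

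\head{Sources of the method.}
The order of the choices, with the combinatorics first and a very small speed last, is that of Anosov and Katok \cite{AK}. Our first approximation uses the handle constructions of Smale \cite{Sm}, Shub \cite{Sh}, and Shub and Sullivan \cite{SS}. Realizing large maps by slow motion goes back to Newhouse, Ruelle and Takens \cite{NRT}. Lemma \ref{steer} is a local form of a theorem of Berger, Gourmelon and Helfter \cite[Theorem D]{BGH}, and its proof follows their scheme. Controlling recurrence by trapping orbits is an idea of Wilson \cite{W}.

\section{Preliminaries}

Throughout, $d=\dim M\ge3$, $m$ is a smooth probability volume on $M$, and $\T=\R/\mathbb Z$. Diffeomorphisms are $C^\infty$, and a perturbation is \emph{small} if it is small in the $C^\infty$ topology. An \emph{$\epsilon$-chain} for $g$ is a finite sequence with $\operatorname{dist}(gx_i,x_{i+1})<\epsilon$. The map $g$ is \emph{chain transitive} if for every $\epsilon>0$ any two points are joined by a nontrivial $\epsilon$-chain.

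\subsection{General position}

A subset of a $d$-manifold is \emph{thin} if its $(d-1)$-dimensional Hausdorff measure is zero. Since $d\ge3$, countable unions of smooth arcs are thin. If $S\subset\R^d$ is thin and $c$ is a smooth arc, then $S-c$ is Lebesgue null, so almost every translate of $c$ misses $S$. Hence an arc whose endpoints miss a closed thin set can be moved off that set by a small isotopy fixing its ends.

We also use the disc theorem \cite{P}: two finite families of disjoint embeddings of a closed $d$-ball (or box) in a connected $d$-manifold, with matching orientations, differ by a compactly supported isotopy.

\subsection{Towers}

\begin{definition}
An \emph{$\epsilon$-tower} for $f$ consists of a compact convex body $C\subset\R^d$, an embedding $e:C\to M$, and finitely many \emph{levels} $f^te(C)$ such that:
\begin{enumerate}
\item the levels are disjoint and have diameter less than $\epsilon$;
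\item their union has $m$-measure greater than $1-\epsilon$;
\item for each level, the maximum of the Jacobian of $f^te$ is less than twice its minimum.
\end{enumerate}
\end{definition}

Having an $\epsilon$-tower is an open condition on $f$.

\begin{lemma}\label{tower}
If $f$ has an $\epsilon$-tower for every $\epsilon>0$, then every $f$-invariant measurable set is null or conull for $m$.
\end{lemma}

\pf Suppose that $E$ is invariant and $0<m(E)<1$. Approximating $1_E$ by a continuous function, we see that its averages over the levels of an $\epsilon$-tower tend to $1_E$ in $L^1$ as $\epsilon\to0$. So for small $\epsilon$, the set $E$ fills more than $9/10$ of one level and less than $1/10$ of another. By invariance and item 3, $e^{-1}(E)$ fills both more than $4/5$ and less than $1/5$ of $C$. This is absurd.\qed

\section{Gates}

\begin{definition}
A \emph{gate} of period $q$ for $f$ consists of a bounded connected open set $V\subset\R^{d-1}$ and a chart of $M$ defined on a neighborhood $\Omega\subset V\times\R$ of $Z=V\times[0,1]$, such that:
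\begin{enumerate}
\item $\Omega,f\Omega,\dots,f^{q-1}\Omega$ are disjoint;
\item near $Z$, the map $f^q$ is the time-one map of a smooth field $a(y,s)\partial_s$, where $a\ge0$ vanishes exactly on $Z$.
\end{enumerate}
The \emph{reservoir} of the gate is $\bigcup_{j<q}f^jZ$. Its \emph{measure} is the average of the images of normalized Lebesgue measure on $Z$ under $f^j$, $0\le j<q$.
\end{definition}

The measure of a gate is $f$-invariant and absolutely continuous. The function $a$ is flat along $Z$.

The orbits that converge to $V\times\{0\}$ from below form a manifold $V\times\T$, the \emph{entrance} of the gate. Its coordinates are $y$ and the flow time $\theta$ modulo one. The orbits that emerge from $V\times\{1\}$ form another copy of $V\times\T$, the \emph{exit}.

Given finitely many gates with disjoint reservoirs, let $\Sigma^-$ be the disjoint union of their entrances and $\Sigma^+$ that of their exits. The orbits that belong to both define a diffeomorphism $\sigma$ from an open subset of $\Sigma^+$ onto an open subset of $\Sigma^-$. We draw an \emph{arrow} from one gate to another if some orbit leaves the first and enters the second.

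\begin{definition}
The map $f$ is \emph{tame} with respect to these gates if:
\begin{description}
\item[(T1)] almost every point is in a reservoir or has its orbit in both $\Sigma^+$ and $\Sigma^-$;
\item[(T2)] there are closed thin sets $S^\pm\subset\Sigma^\pm$ such that the graph of $\sigma$ is relatively closed in $(\Sigma^+\setminus S^+)\times(\Sigma^-\setminus S^-)$;
\item[(T3)] every gate can be reached from every gate by following arrows.
\end{description}
\end{definition}

By (T1) the domain and range of $\sigma$ are conull.

To \emph{modify} $f$ at a gate is to precompose it with a diffeomorphism compactly supported in $\Omega$. A compactly supported change of the field $a\partial_s$ near $Z$ is a modification. Put
\[
a_0(s)=e^{1/s}\ \ (s<0),\qquad a_0(s)=0\ \ (0\le s\le1),\qquad a_0(s)=e^{1/(1-s)}\ \ (s>1).
\]
Let $\Delta$ be an open disc with $\overline\Delta\subset V$. Since $a$ and $a_0$ are flat along $Z$, a cutoff interpolation gives an arbitrarily small modification after which $a=a_0$ near $\overline\Delta\times[0,1]$. We call this \emph{normalizing} over $\Delta$. It changes $\sigma$ only by smooth shifts of $\theta$ depending on $y$, so it preserves tameness. In the rest of this section the gate is normalized.

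\subsection{Steering}

The modifications in the next lemma are supported in a compact part of the collar $\Delta\times(-\omega_0,0)$, and every orbit of the collar crosses that part. The \emph{transit map} sends the unmodified orbit followed before the crossing to the one followed after it. It is a compactly supported diffeomorphism of $\Delta\times\T$.

\begin{lemma}\label{steer}
Let $\Psi$ be a diffeomorphism of $\Delta\times\T$ isotopic to the identity with compact support. Let $K\subset\Delta\times\T$ be compact and $\omega_0>0$. There is an arbitrarily small modification in $\Delta\times(-\omega_0,0)$ whose transit map equals $\Psi$ on $K$. The same holds in $\Delta\times(1,1+\omega_0)$.
\end{lemma}

\pf The second statement is the first with time reversed. Identify $\Delta$ with $\R^{d-1}$. Call a diffeomorphism \emph{accessible} if it satisfies the conclusion for all $K$ and $\omega_0$. Compositions of accessible maps are accessible, since the second modification can be placed closer to $s=0$ than the first.

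Accessible maps are also closed under $C^\infty$ convergence on compact sets. Indeed, if $\Psi_j\to\Psi$, then $\Psi_j^{-1}\Psi$ agrees on $K$ with diffeomorphisms that tend to the identity and have a fixed compact support. Split each of these into two factors tending to the identity, each supported over a proper arc of $\T$. The factors lift to two fixed fundamental domains of the collar, where they are small modifications for large $j$. Then realize $\Psi_j$ closer to $s=0$.

We exhibit three kinds of accessible flows. Here $\chi$ is a bump function, and $\omega\to0$.
\begin{enumerate}
\item \emph{The flow of a compactly supported field $\xi(y)$.} Add $e^{-1/(16\omega)}\chi(s/\omega)\xi(y)$ to $a_0\partial_s$, with support in the window $-8\omega\le s\le-4\omega$. This term tends to zero in $C^\infty$. The transit map is the flow of $\xi$ for a time $\tau_\omega\ge c\,\omega e^{1/(16\omega)}$. Multiplying the term by a number in $[-1,1]$ gives any time in $[-\tau_\omega,\tau_\omega]$.

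\item \emph{The flow of $u(y)\partial_\theta$, with $u$ compactly supported.} Add $u(y)\omega^{-1}\chi(s/\omega)$ to $1/a_0$, with $\int\chi=\pm1$. The change of $a_0$ tends to zero in $C^\infty$.

\item \emph{A shear $(y,\theta)\mapsto(y+v(\theta),\theta)$.} Use item 1 to contract a large ball of $\R^{d-1}$ by the factor $\lambda=e^{-\tau_\omega}$. Undo the contraction in the still slower window $-2\omega\le s\le-\omega$. In between, near $s=-3\omega$, apply the shear by $\lambda v(\theta)$. We cut it off in $y$ and spread it over two fundamental domains by a partition of unity in flow time. There the $k$-th derivatives of flow time are at most $e^{C_k/\omega}$, while $\lambda$ is doubly exponentially small. So this modification also tends to zero, and the total transit map on $K$ is the given shear.
\end{enumerate}

By the product formulas for flows, sums and brackets of these fields have accessible flows whenever they are complete. We have
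\[
[v(\theta)\partial_{y_1},\xi(y)]=v\,\partial_{y_1}\xi,\qquad
[v(\theta)\partial_{y_1},u(y)\partial_\theta]=v\,(\partial_{y_1}u)\,\partial_\theta-uv'\,\partial_{y_1}.
\]
On any given compact set we therefore obtain all finite sums of fields $v(\theta)\xi(y)$ and $v(\theta)u(y)\partial_\theta$. These are dense, so every compactly supported field has an accessible flow. Finally, $\Psi$ is a limit of compositions of such flows.\qed

\subsection{Channels}

Fix an even integer $p$. Let $\|\cdot\|$ be the $\ell^p$ norm on $\R^{d-1}$, $B$ its closed unit ball, and $e_1,e_2$ the first two basis vectors. On $\partial B$ the function $y_1$ has only the critical points $\pm e_1$. Let $Y$ be its gradient on $\partial B$, extended homogeneously with degree one. The flow of $Y$ preserves $\|y\|$ and does not decrease $y_1$. It carries compact subsets of $\partial B\setminus\{-e_1\}$ uniformly to $e_1$.

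\begin{lemma}\label{channel}
Let $D=b+\ell B\subset\Delta$, identified affinely with $B$, and let $r<1$. There are modifications supported over $D$, in any prescribed neighborhood of $D\times[0,1]$, indexed by a sequence $\eta\to0$ and tending to zero, such that:
\begin{enumerate}
\item $V\setminus D$ is a gate.
\item The orbits entering over $\inte B$ cross to the exit. Their transit map $h$ is a diffeomorphism of $\inte B\times\T$ that does not decrease $y_1$ and is the identity on $rB\times\T$.
\item If $z_j\to z\in\partial B\times\T$ and $y(z)\ne-e_1$, then $y(hz_j)\to e_1$.
\item Over $rB$ a crossing takes $(1+o(1))/\eta$ returns to $\Omega$, and the speed on $rB\times[0,1]$ is $\eta$.
\end{enumerate}
\end{lemma}

We say that we have opened a \emph{channel} over $D$.

\pf Take smooth functions $\alpha,\beta\ge0$ of $\|y\|$, vanishing for $\|y\|\ge1$. Require that $\alpha>0$ on $\inte B$, that $\alpha=1$ and $\beta=0$ on $rB$, and that $\alpha=\beta^2$ near $\partial B$. Let $\chi(s)\ge0$ be a cutoff equal to one on $[0,1]$, and use the field
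\[
(a_0+\eta\alpha\chi)\,\partial_s+\eta\beta\chi\,Y .
\]
The transit map shifts $\theta$ and moves $y$ along $Y$, by amounts depending only on $\|y\|$. Near $\partial B$ the crossing of $[0,1]$ lasts $1/(\eta\alpha)$, so $Y$ acts for a time at least $\beta/\alpha=1/\beta$. This proves item 3.

Over $rB$ the crossing time is $\int ds/(a_0+\eta\chi)=(1+o(1))/\eta$, the integral being over a fixed interval containing the support of $\chi$. It is continuous in $\eta$, so the shift of $\theta$ is an integer for a sequence $\eta\to0$. The other assertions are immediate.\qed

\section{The first approximation}

\begin{prop}\label{start}
Every chain transitive diffeomorphism $g$ is a uniform limit of tame diffeomorphisms isotopic to $g$.
\end{prop}

\pf Fix a small $\epsilon>0$. We first arrange a single periodic sink next to a single periodic source, and then turn the pair into a gate.

\head{Placing the sinks and sources.}
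Go twice around a closed $\epsilon$-chain, and perturb the result to a closed $2\epsilon$-chain $(x_i)_{i\in\mathbb Z/q}$ of distinct points. The handle decomposition of a sufficiently fine triangulation gives a Morse--Smale field $X$ all of whose orbits have diameter as small as we please \cite{Sh,SS}. We take it gradient-like for a self-indexing Morse function, and equal to $(u,-v)$ in charts at its zeros. The \emph{index} of a zero is its unstable dimension.

Near each $x_i$ choose an orbit running from a source to a sink, with disjoint closures $J_i$. Adjust $X$ in the middle of $J_i$ so that its germ along $J_i$ is the germ of the radial field of $\R^d\cup\{\infty\}$ along a ray. This germ has a reflection symmetry.

If the triangulation is fine enough, every sink is joined to the sinks of the $J_i$ by an $O(\epsilon)$-chain of sinks. Using shortest chains, define a map $\pi$ from sinks to sinks with $\operatorname{dist}(gz,\pi z)=O(\epsilon)$. It follows the cycle $(J_i)$, and it eventually takes every sink into that cycle. Define $\pi'$ on the sources in the same way, running backwards, with $\operatorname{dist}(g\pi'z,z)=O(\epsilon)$.

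After a preliminary perturbation, the finitely many points and small arcs that we now wish to move are disjoint. They can be moved within disjoint balls of diameter $O(\epsilon)$, because $d\ge3$. So $g$ is isotopic to a map $\phi$, at distance $O(\epsilon)$ from it, such that:
\begin{enumerate}
\item[(i)] $\phi$ takes a neighborhood of $J_i$ to one of $J_{i+1}$, preserving $X$, and $\phi^q$ is the identity near $J_0$;
\item[(ii)] $\phi(z)\in W^s(\pi z)$ for every sink $z$, and $\phi^{-1}(z)\in W^u(\pi'z)$ for every source $z$;
\item[(iii)] $\phi W^u(z)$ is transverse to $W^s(z')$ for all zeros $z,z'$.
\end{enumerate}
In (i), orientation decides at each step whether we use the reflection. It is used an even number of times, because the chain goes twice around the same loop. Item (iii) holds near the $J_i$ by (i), and elsewhere after a generic perturbation.

\head{The dynamics of $f_0=X^T\phi$.}
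Here $X^T$ is the time-$T$ map of $X$, with $T$ large. Let $U_k$ be the union of the unstable manifolds of the zeros of index at most $k$. Let $W_k$ be the union of the stable manifolds of those of index at least $k$. These sets are compact. By (iii), $\phi U_k\cap W_{k+1}=\emptyset$, and $P_k=U_k\cap\phi^{-1}W_k$ is finite.

Choose open sets $N_0\subset\dots\subset N_d=M$ with $U_k\subset N_k$ and $\phi\overline N_k\cap W_{k+1}=\emptyset$, taking $N_0$ to be a union of small balls around the sinks. For large $T$ we have $f_0\overline N_k\subset N_k$. So the \emph{index} $\min\{k:z\in N_k\}$ of a point $z$ does not increase along orbits, and it is eventually constant in each direction of time.

Consider an orbit segment of constant index $k$. Apart from its ends, its points are close to $U_k$, being images of points of $\phi\overline N_k$. Their $\phi$-images are close to $W_k$, since otherwise the next point would be in $N_{k-1}$. The segment therefore stays close to $P_k$, and each step passes through the chart of one zero of index $k$.

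This is Smale's horseshoe situation. By (iii) and the linear form of $X$, there are invariant cones of dimensions $k$ and $d-k$, with expansion and contraction by at least $ce^T$. The constant $c$ and the number $|P_k|$ of symbols do not depend on $T$. Thus, for each $j$, the points that stay there for all forward time are covered by $O(|P_k|^j)$ tubes of width $O((ce^T)^{-j})$ around uniformly Lipschitz $(d-k)$-discs. The backward statement is symmetric. For large $T$ we conclude:
\begin{equation}\label{dim}
\begin{split}
\dim_H\{\text{points of eventual forward index }k\}&\le d-k+\tfrac12,\\
\dim_H\{\text{points of eventual backward index }k\}&\le k+\tfrac12 .
\end{split}
\end{equation}
By (i) and (ii), an orbit of forward index $0$ converges to the periodic sink. An orbit of backward index $d$ comes from the periodic source. By (\ref{dim}), almost every orbit does both.

Let $S^+$ be the set of orbits that never enter $N_1$, and $S^-$ the set of orbits contained in $\overline N_{d-2}$. These sets are closed, and they are thin by (\ref{dim}). Suppose that $z\notin S^+$ and $z'\notin S^-$. Some iterate of a neighborhood of $z$ lies in $N_1$, and some iterate of a neighborhood of $z'$ misses $N_{d-2}$. As $N_1\subset N_{d-2}$ is forward invariant, passages from the first neighborhood to the second have bounded length. Hence the correspondence between orbits leaving the source and orbits reaching the sink has closed graph away from $S^\pm$.

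\head{Making the gate.}
Near $J_0$ we have $f_0^q=X^{qT}$. Take very small round balls around the two ends of $J_0$, and join them by a thin closed tube of orbit segments around $J_0$. Call the union $H$. Let $\chi\ge0$ vanish exactly on $H$ and equal one outside a small neighborhood of $H$. Precompose $f_0$ with $X^{-qT}(\chi X)^{qT}$, and call the result $f$. It is isotopic to $g$ and at distance $O(\epsilon)$ from it.

With the side of the tube removed, $H$ is diffeomorphic to $V\times[0,1]$ for an open disc $V$. We let $V\times\{0\}$ be the exposed part of the sphere around the sink, and $V\times\{1\}$ that of the sphere around the source. Extending the coordinates along the orbits of $X$ gives a gate. Its map $\sigma$ is obtained from the correspondence above by restriction and by smooth shifts of $\theta$. So (T1) and (T2) hold, and (T3) is trivial.\qed

\section{The inductive step}

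\begin{prop}\label{step}
Let $f$ be tame, let $\nu$ be the measure of one of its gates, and let $\epsilon>0$. There is an arbitrarily small perturbation $f'$ of $f$ that is tame, has an $\epsilon$-tower, and has a gate whose measure is within $\epsilon$ of $\nu$ in total variation.
\end{prop}

The proof occupies this section. We call the given gate the \emph{main} gate. Fix a small $\delta>0$; the constants in $O(\delta)$ depend only on $d$.

\subsection{The model}

Choose $p$ so large that $B\supset(1-\delta)[-1,1]^{d-1}$, and put $r=1-\delta$. The box
\[
N=[-1+2\delta,1-2\delta]^{d-1}\times[\delta,1-\delta]
\]
is contained in $rB\times\T$. Choose a cylinder $C\subset\inte N$ that fills all but a fraction $O(\delta)$ of $B\times\T$ and has the form
\[
C=\{\|x\|\le1,\ 0\le s\le1\}.
\]
Here $x\in\R^{d-1}$ is an affine function of $(y_2,\dots,y_{d-1},\theta)$, and $s$ is an increasing affine function of $y_1$ with $s=1/2$ at $y_1=0$. Fix a slightly larger cylinder
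\[
\widehat C=\{\|x\|\le1+\tau,\ -\tau\le s\le1+\tau\}\subset\inte N,
\]
which we call the \emph{core}.

Let $\beta_*$ be a smooth function of $\|x\|$ that is zero for $\|x\|\le1$ and positive otherwise. Take a compactly supported field on $\inte(3B)\times\T$ which near $\widehat C$ equals
\begin{equation}\label{model}
(a_0(s)+\beta_*^2)\,\partial_s+\beta_*\,Y(x).
\end{equation}
Require its $y_1$-component to be nonnegative everywhere and positive on $(2B\times\T)\setminus C$. Let $G$ be its flow at a small positive time. We may assume the following.
\begin{itemize}
\item $G^{-1}(B\times\T)\subset2B\times\T$, and $G^{\pm1}\widehat C$ lies in the part of $N$ where (\ref{model}) holds.
\item On the closure of the \emph{bottom} $\widehat C\setminus G\widehat C$ of the core, $s<0$ and so $y_1<0$. On the closure of the \emph{top} $\widehat C\setminus G^{-1}\widehat C$, $s>1$ and so $y_1>0$.
\end{itemize}
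By compactness there is $c>0$ with
\begin{equation}\label{gain}
y_1(z)-y_1(G^{-1}z)\ge c\qquad\text{for }z\in(B\times\T)\setminus\widehat C .
\end{equation}
The map $G$ will be the return map at the new gate.

\subsection{Choosing the itinerary}

Any finite family of disjoint small cubes in a connected open set lies in a disc. So at each gate we can choose a disc $\Delta$, with $\overline\Delta\subset V$, such that:
\begin{itemize}
\item the parts of the reservoirs not over these discs have measure less than $\delta$, for both $m$ and $\nu$;
\item the points outside the reservoirs whose orbits do not have both ends over these discs have $m$-measure less than $\delta$;
\item every arrow is realized by an orbit with both ends over these discs.
\end{itemize}
Normalize over the discs. If this is done close enough to the gates, the three properties persist. We still call the map $f$.

\head{Covering the reservoirs.}
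In each $\Delta$ choose disjoint \emph{grid discs} $b+\ell B$, all with the same radius $\ell$, centered on a fine grid. We arrange that the parts of the reservoirs not over grid discs have measure $O(\delta)$ for $m$ and $\nu$. Take $\ell$ so small that, for $0\le j<q$, the map $f^j$ sends each set $(b+\ell B)\times[s,s+\ell]\subset Z$ to a set of diameter less than $\delta$, with Jacobian varying by a factor less than two.

\head{Covering the rest.}
Let $\mathcal O\subset\Sigma^+$ be the open set of orbits in the domain of $\sigma$ whose two ends lie over the discs $\Delta$ and outside $S^\pm$. Choose disjoint closed coordinate cubes in $\mathcal O$, and finitely many lifts of each to $M$, so that the lifts cover the complement of the reservoirs up to measure $O(\delta)$. After subdividing and slightly shrinking the cubes, each chosen lift has diameter less than $\delta$, and its Jacobian varies by a factor less than two. For each arrow, \emph{reserve} one orbit of $\mathcal O$ that realizes it and is outside the cubes.

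By (T3) we can add further small cubes and arrange all the cubes in a cycle $Q_1,\dots,Q_k$, in which $\sigma Q_i$ enters the gate that $Q_{i+1}$ leaves. We make the cycle visit each gate at least as many times as it has grid discs.

Let $\iota_i$ be the identity if $\sigma$ preserves the coordinate orientations on $Q_i$, and the reflection $y_2\mapsto-y_2$ otherwise. We may assume that $\iota_k\cdots\iota_1$ is the identity. To achieve this, go around a second time, using a small new cube next to each old one.

Enlarge the $Q_i$ slightly to disjoint closed cubes $K_i\subset\mathcal O$ that miss the reserved orbits. To the visit between $Q_{i-1}$ and $Q_i$ assign a disc $D_i=b_i+\ell_iB\subset\Delta$ at the gate concerned. The $D_i$ are to be disjoint. We use every grid disc, and further small discs when these run out.

\subsection{Wiring}

A channel transmits a whole solid torus of orbits, while $\sigma$ is under control only on cubes. The next lemma places these solid tori so that their remaining parts do no harm. Indices are taken modulo $k$.

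\begin{lemma}\label{wire}
There are embeddings $\gamma_i^\pm:B\times\T\to\Sigma^\pm$, with disjoint images $A_i^\pm$ that miss $S^\pm$ and the reserved orbits, such that:
\begin{enumerate}
\item Compactly supported isotopies of the sets $\Delta\times\T$ take the standard parametrizations of the $D_i\times\T$ to the $\gamma_i^+$, and likewise to the $\gamma_i^-$.
\item $\gamma_i^+$ maps $N$ affinely onto $Q_i$.
\item $\sigma(A_i^+)$ meets $A_j^-$ only if $j=i+1$.
\item Let $\rho_i=(\gamma_{i+1}^-)^{-1}\sigma\gamma_i^+$. The partial maps $\rho_1,\dots,\rho_{k-1}$ and $G^{-1}\rho_k$ preserve $y_1$ wherever they are defined. On $N$ they are defined and equal to $\iota_1,\dots,\iota_k$, except that for $G^{-1}\rho_k$ we restrict to the points whose image under $G\iota_k$ lies in $B\times\T$.
\end{enumerate}
\end{lemma}

\pf Let $I=[\delta/2,1-\delta/2]$. Let $w\ge0$ be a smooth function that vanishes exactly on $[\delta,1-\delta]$. Take orientation preserving charts $\kappa_i:\R^{d-1}\times\R\to\inte K_i$. By the disc theorem there are diffeomorphisms $\Phi^\pm$ of the sets $\Delta\times\T$, isotopic to the identity with compact support, such that for small $y$ and $\theta$ near $I$,
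\begin{equation}\label{cross}
\Phi^+(b_i+y,\theta)=\kappa_i(y,\theta),\qquad
\Phi^-(b_{i+1}+y,\theta)=\sigma\kappa_i(\iota_iy+w(\theta)e_2,\theta).
\end{equation}
Consider the circles $c_i^\pm=\Phi^\pm(\{b_i\}\times\T)$. Call their parts over $I$ \emph{fixed} and the remaining arcs \emph{free}.

First move the free arcs of the $c_i^+$ off $S^+$, off the reserved orbits, and off the $\sigma$-preimages of the fixed parts of the $c_j^-$. By (T2), the set $S^-\cup\bigcup_i\sigma(c_i^+)$ is now closed, and it is thin. Move the free arcs of the $c_j^-$ off this set and off the reserved orbits. Both moves are possible because $w>0$ at the ends of $I$. We absorb them into $\Phi^\pm$. Now $\sigma(c_i^+)$ meets $c_j^-$ only if $j=i+1$, and only along the segment $\delta\le\theta\le1-\delta$.

For small $\lambda$ put $\gamma_i^\pm(y,\theta)=\Phi^\pm(b_i+\lambda y,\theta)$, with $y\in3B$. These tubes miss $S^\pm$ and the reserved orbits. By (T2) and compactness, as $\lambda\to0$ the pairs of points of the tubes that are related by $\sigma$ accumulate only on the common segments. There (\ref{cross}) applies. So for small $\lambda$, item 3 holds and
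\[
\rho_i(y,\theta)=\bigl(\iota_i(y-\lambda^{-1}w(\theta)e_2),\ \theta\bigr)
\]
wherever $\rho_i$ is defined. This map preserves $y_1$ and equals $\iota_i$ on $N$.

By the disc theorem there is a diffeomorphism $\Theta$, isotopic to the identity with support in $\bigcup\inte K_i$, such that each $\Theta\gamma_i^+$ maps $N$ affinely onto $Q_i$. Replace every $\gamma_i^+$ by $\Theta\gamma_i^+$ and every $\gamma_i^-$ by $(\sigma\Theta\sigma^{-1})\gamma_i^-$, extending $\sigma\Theta\sigma^{-1}$ by the identity. This does not change the relation defined by $\sigma$ between the tubes. It moves neither $S^\pm$ nor the reserved orbits. Finally, replace $\gamma_1^-$ by $\gamma_1^-G^{-1}$ and restrict all the embeddings to $B\times\T$.\qed

\head{The definition of $f'$.}
Use Lemma \ref{steer} below each gate to steer $A_i^-$ onto $D_i\times\T$ by $(\gamma_i^-)^{-1}$. Use it above each gate to steer $D_i\times\T$ onto $A_i^+$ by $\gamma_i^+$. Make these modifications so close to the gates that they miss the chosen lifts of the cubes.

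Then, closer still, open a channel over each $D_i$, with transit map $h_i$ and speed less than $\ell$. Leave at least one fundamental domain between the steering and the channel. The grid discs of the main gate all receive the same speed $\eta$, which is chosen last. All other speeds are fixed.

The resulting map $f'$ is as close to $f$ as we wish. Each old gate survives over the connected set $V\setminus\bigcup D_i$. The new entrances and exits of these gates are $\Sigma^-\setminus\bigcup A_i^-$ and $\Sigma^+\setminus\bigcup A_i^+$.

\subsection{The new map is tame}

We use the coordinates of $B\times\T$ on all the $A_i^\pm$. An orbit that crosses channel $i$ and later reaches another channel reaches channel $i+1$ next. Along the way $y_1$ does not decrease. The return map to the entrance of channel $1$ is
\[
R=\rho_kh_k\cdots\rho_1h_1,
\]
and $R=G$ on a neighborhood of $\widehat C\cup G^{-1}\widehat C$.

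Lift $N$ to the unmodified fundamental domain just below channel $1$, and let $e$ be this lift. On a connected neighborhood of $e(C)$, the first return of $f'$ takes a constant time $q'$ and is given by $G$. By (\ref{model}), $\{\|x\|<1\}\times[0,1]$ is a gate of period $q'$. This is the \emph{new gate}.

Since $R$ is injective and agrees with $G$ as stated, an orbit can enter the core only at the bottom and leave it only at the top. It cannot come back afterwards, because $y_1$ does not decrease. Together with (\ref{gain}) this gives:
\begin{quote}
$(*)$ \ The visits of an orbit to the core form a single run of consecutive returns. Outside this run the orbit crosses the channels a bounded number of times.
\end{quote}

\head{Property (T1).}
Discard the orbits that meet the boundary of a channel, the complement of the domain or range of $\sigma$, or the hypersurface $\|x\|=1$ in the core. Discard also those that meet the exceptional set of (T1) for $f$. They form a null set.

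Consider any other point outside the new reservoirs. If its forward orbit crosses channels only finitely often, it enters an old gate. Otherwise, by $(*)$, it eventually stays in the core. By (\ref{model}) it then has $\|x\|<1$ and enters the new gate. The backward direction is the same.

\head{Property (T2).}
An orbit from an exit to an entrance of $f'$ is a sequence of \emph{steps} of three kinds: an application of $\sigma$, the crossing of a channel, and a run from the bottom to the top of the core. We stop an orbit that enters the new gate when it reaches the bottom of the core. We start an orbit that leaves the new gate at the top. By $(*)$ the number of steps is bounded.

Take a sequence of such orbits whose initial and final points converge in the exits and entrances of $f'$. The $A_i^\pm$ and the core are compact, so we may assume that the orbits converge step by step. Call a limit step \emph{singular} if it is not itself a piece of an orbit. A singular step either begins in a \emph{repelling set} or ends in an \emph{attracting set}, as follows.
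\begin{itemize}
\item A limit of applications of $\sigma$ begins in $S^+$ or ends in $S^-$, by (T2) for $f$.
\item A limit of crossings begins on the circle $y=-e_1$ or ends on the circle $y=e_1$, by Lemma \ref{channel}.
\item For a singular limit of runs the lengths tend to infinity, so $\|x\|$ tends to one from above. By (\ref{model}), $Y$ acts for a time at least $1/\beta_*\to\infty$. So the limit begins on the arc $x=-e_1$ in the closure of the bottom, or ends on the arc $x=e_1$ in the closure of the top.
\end{itemize}

In a limit sequence of steps, \emph{an attracting set is never followed by a repelling set}. Indeed, $S^\pm$ misses the $A_i^\pm$, so $S^+$ can occur only at the very beginning and $S^-$ only at the very end. On the other attracting sets $y_1>0$, on the other repelling sets $y_1<0$, and $y_1$ does not decrease.

Let $\widetilde S^-$ be the set of points in the entrances of $f'$ that lie in an attracting set or are reached from one by nonsingular steps. Define $\widetilde S^+$ symmetrically from the repelling sets. Apart from $S^\pm$, these are countable unions of smooth images of subsets of arcs. Hence they are thin.

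Suppose that our limit has a singular step. If the first such step begins in a repelling set, the initial point is in $\widetilde S^+$. Otherwise it ends in an attracting set, and then so does every later singular step. In that case the final point is in $\widetilde S^-$. If there is no singular step, the limit is an orbit.

The same argument, applied to sequences of steps that start on the compact attracting arcs, shows that $\widetilde S^-$ is closed. Symmetrically $\widetilde S^+$ is closed. This proves (T2).

\head{Property (T3).}
The reserved orbits keep the old arrows. By (T1) there are arrows into and out of the new gate. These are not loops, since $y_1$ cannot decrease from the top of the core to the bottom. So they join the new gate to old gates in both directions.

\subsection{The tower and the measure}

The sets $f'^{\,t}e(C)$, $0\le t<q'$, are disjoint. We select two families among them.

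Between channels $i$ and $i+1$, the set $e(C)$ travels along the orbits of an affine copy of $C$ that fills all but a fraction $O(\delta)$ of $Q_i$. It therefore passes through each chosen lift of $Q_i$, and fills all but a fraction $O(\delta)$ of it.

Next let $D_i$ be a grid disc, with speed $\eta_i$, at a gate of period $q$. Inside $D_i\times[0,1]$ the successive returns of $e(C)$ are affine copies of $C$ of height less than $\eta_i$, each the translate of the one before by $\eta_i$. They fill all but a fraction $O(\delta)+O(\eta_i)$ of $D_i\times[0,1]$. Apart from the first and last copies, their images under $f^j$, $0\le j<q$, are also iterates of $e(C)$ under $f'$.

By the choice of the cubes and of $\ell$, the members of both families have diameter less than $\delta$, and their Jacobians vary by a factor less than two. If the speeds are small, they cover $M$ up to measure $O(\delta)$. So they form an $O(\delta)$-tower.

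Finally let $\nu'$ be the measure of the new gate. Suppose that the main gate has period $q$ and has $j$ grid discs, and let $\eta\to0$. The rest of the circuit takes a fixed time, so
\[
q'=(1+o(1))\,jq/\eta .
\]
Hence all but a fraction $o(1)$ of the $q'$ iterates of $e(C)$ belong to the second family and lie over these $j$ discs. They have equal $\nu$-measure, and on each of them $\nu'$ is the same constant multiple of $\nu$. Their union has $\nu$-measure $1-O(\delta)-o(1)$. Therefore
\[
\|\nu'-\nu\|=O(\delta)+o(1).
\]
Taking $\delta$ and then $\eta$ small proves Proposition \ref{step}.\qed

\section{Passing to the limit}

\subsection{Proofs of the theorems}

\pf (Theorem \ref{main}) A map as in item 2 has a dense orbit, and a uniform limit of such maps is chain transitive.

Conversely, let $g$ be chain transitive and let $\epsilon>0$. Proposition \ref{start} gives a tame map $f_0$ isotopic to $g$ and within $\epsilon$ of it. Let $\nu_0$ be the measure of its gate. Apply Proposition \ref{step} repeatedly, each time taking the newest gate as the main one. We get tame maps $f_n$ with $2^{-n}$-towers, and absolutely continuous $f_n$-invariant probabilities $\nu_n$ with
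\[
\|\nu_n-\nu_{n-1}\|<2^{-n}.
\]
Each perturbation may be as small as we like. So we can arrange that the $f_n$ converge in $C^\infty$ to a diffeomorphism $f$ isotopic to $g$ and within $2\epsilon$ of it. Since having a tower is an open condition, we can also arrange that $f$ has a $2^{-n}$-tower for every $n\geq1$.

The $\nu_n$ converge in total variation to a probability $\nu\ll m$. Passing to the limit in $\int\psi\circ f_n\,d\nu_n=\int\psi\,d\nu_n$ for continuous $\psi$ shows that $\nu$ is $f$-invariant. The set where $d\nu/dm>0$ is invariant modulo null sets and is not null. By Lemma \ref{tower} it is conull, so $\nu$ is equivalent to $m$. By the same lemma $\nu$ is ergodic.\qed

\pf (Theorem \ref{isotopy}) By Moser's theorem \cite{M}, applied to densities if $M$ is not orientable, every diffeomorphism is isotopic to one that preserves $m$. The recurrent points of such a map are dense. As $M$ is connected, the map is chain transitive, and Theorem \ref{main} applies.\qed

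\subsection{Two remaining problems}

The first problem is whether the invariant measure in Theorem \ref{isotopy} can be a smooth volume. Our construction gives very little mass to the regions added at late stages, and we see no way to keep the density bounded below.

The second is the case of surfaces. There a curve is not thin, and the solid tori of Lemma \ref{wire} become annuli that cannot be kept apart by general position. The unwanted connections would have to be controlled by some other means.

\end{document}
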